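\documentclass[12pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}{Definition}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title[Ample normal bundles and projectivity]
{Projectivity of compact K\"ahler manifolds containing submanifolds with ample normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler manifold is projective if it contains a compact submanifold of positive dimension and codimension with ample normal bundle, and that the class of a smooth curve with ample normal bundle is an interior point of the dual K\"ahler cone. This settles two conjectures of Oguiso and Peternell, the first with a stronger conclusion than was expected. The phenomenon is local along the submanifold: if a neighborhood of a projective submanifold with non-pseudoeffective conormal bundle is mapped meromorphically into a compact K\"ahler manifold, then the image lies in a Moishezon subvariety. The analytic basis of these results is a mass estimate for closed semipositive $(1,1)$-forms on a thin tube. Its proof resembles the boundary layer argument that Deng, Hu and Qin used for direct image bundles of families of circular domains.
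\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $Z\subset X$ be a compact submanifold with normal bundle $N$. Throughout the paper, manifolds are connected and submanifolds have positive dimension and positive codimension. We write $a(X)$ for the algebraic dimension of $X$ and $\K(X)\subset H^{1,1}(X,\R)$ for the K\"ahler cone. The classes in the closure of $\K(X)$ are called nef. A class in $H^{n-1,n-1}(X,\R)$ is an interior point of the dual K\"ahler cone $\K^*(X)$ exactly when it is positive on every nonzero nef class.

If $Z$ is a hypersurface and $N$ is ample, then the line bundle $\OO(Z)$ is big. Moishezon's theorem \cite{Moi66} therefore gives the following classical fact.

\begin{thm}\label{thm:classical}
A compact K\"ahler manifold containing a smooth hypersurface with ample normal bundle is projective.
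\end{thm}

In higher codimension $Z$ does not define a line bundle and need not move in $X$, so there is no evident source of meromorphic functions. Oguiso and Peternell proposed the following statements; the first is taken up again in \cite{Pet12}.

\begin{conj}[{\cite[Conjectures 4.2 and 4.1]{OP04}}]\label{conj}
Assume that $N$ is ample.
\begin{itemize}
\item[(1)] $a(X)\geq \dim Z+1$.
\item[(2)] If $Z$ is a curve, then $[Z]$ is an interior point of $\K^*(X)$.
\end{itemize}
\end{conj}

The aim of this paper is to prove both parts. In the first part we obtain the largest possible value of $a(X)$.

\begin{thm}\label{thm:ample}
A compact K\"ahler manifold containing a compact submanifold with ample normal bundle is projective.
\end{thm}

\begin{thm}\label{thm:curve}
Let $C$ be a smooth compact curve with ample normal bundle in a compact K\"ahler manifold $X$. Then $[C]$ is an interior point of $\K^*(X)$.
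\end{thm}

Let us compare these theorems with earlier work. Oguiso and Peternell \cite{OP04} proved that $X$ is projective when $Z$ is a curve and $N\otimes T_Z$ is ample, which covers curves of genus at most one. They also obtained partial results for threefolds by classification theory. Further special cases are treated in \cite{Pet12}. When $X$ is already known to be projective, Theorem \ref{thm:curve} follows from Ottem's theorem that $[C]$ is a big curve class \cite{Ott16}. Lin \cite{Lin} derived algebraicity properties of Albanese varieties, Ricci-flat manifolds and threefolds from the positivity of a rational curve class. The conclusion of Theorem \ref{thm:ample} was not the expected one: \cite{OP04} and \cite{Pet12} describe a candidate for a K\"ahler threefold with $a(X)=2$ containing a curve with ample normal bundle. By Theorem \ref{thm:ample} there is no such threefold.

Our argument needs less than ampleness, and it uses only a neighborhood of $Z$. Two definitions are required for the general statements.

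\begin{defn}\label{def}
Let $Z$ be a compact submanifold of a complex manifold $Y$, with normal bundle $N$.
\begin{itemize}
\item[(1)] Let $P(N)$ be the bundle of lines in $N$ and $\OO(-1)$ its tautological line bundle. The conormal bundle of $Z$ is \emph{pseudoeffective} if $\OO(1)$ has a singular Hermitian metric whose curvature current is positive. Equivalently, there is a plurisubharmonic function $u\not\equiv-\infty$ on the complement of the zero section of $N$ with $u(\lambda v)=u(v)+\log|\lambda|^2$ for $\lambda\in\C^*$.
\item[(2)] A meromorphic map $f:Y\dashrightarrow X$ has \emph{Zariski dense image} if its image is not contained in a proper closed analytic subset of $X$.
\end{itemize}
\end{defn}

If $N$ is ample, then $Z$ is projective and its conormal bundle is not pseudoeffective (see \S\ref{sec:ample}). So Theorems \ref{thm:ample} and \ref{thm:curve} are special cases of the next two results.

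\begin{thm}\label{thm:general}
Let $Y$ be a complex manifold, not necessarily compact or K\"ahler, and let $Z\subset Y$ be a projective submanifold whose conormal bundle is not pseudoeffective. If a compact K\"ahler manifold $X$ receives a meromorphic map $f:Y\dashrightarrow X$ with Zariski dense image, then $X$ is projective.
\end{thm}

\begin{thm}\label{thm:nef}
Let $Z$ be a compact submanifold of a compact K\"ahler manifold $X$, and assume that its conormal bundle is not pseudoeffective. Then every nonzero nef class on $X$ has nonzero restriction to $Z$.
\end{thm}

Theorem \ref{thm:general} has the following consequences.

\begin{cor}\label{cor:iff}
Under the assumptions of Theorem \ref{thm:nef}, $X$ is projective if and only if $Z$ is projective.
\end{cor}

\begin{cor}\label{cor:moishezon}
Let $Z\subset Y$ be as in Theorem \ref{thm:general}.
\begin{itemize}
\item[(1)] The image of any meromorphic map from $Y$ to a compact K\"ahler manifold lies in a Moishezon subvariety. In particular, if all meromorphic functions on $Y$ are constant, then so are all such maps.
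\item[(2)] If $Y$ is compact and bimeromorphic to a K\"ahler manifold, then $Y$ is Moishezon.
\end{itemize}
\end{cor}

For twistor lines in a twistor space, part (2) is a theorem of Campana \cite{Cam91}, whose proof relies on the deformations of the lines.

None of the hypotheses can simply be dropped. The twistor space of a K3 surface contains curves with normal bundle $\OO(1)^{\oplus 2}$ and has algebraic dimension one, so the K\"ahler condition is needed in Theorem \ref{thm:ample}. Now let $T$ be a non-projective torus. The curve $\{0\}\times\mathbb P^1\subset T\times\mathbb P^1$ shows that a nef normal bundle is not enough. The hypersurface $T\times\mathbb P^1\subset T\times\mathbb P^2$ shows that $Z$ has to be projective in Theorem \ref{thm:general}.

One step of the proofs is related to an idea of Deng, Hu and Qin \cite{DHQ}. In Berndtsson's theorem \cite{Ber09}, a direct image bundle is strictly positive when the weight is strictly plurisubharmonic. For strictly pseudoconvex families of circular domains, such as the unit ball bundle in the dual of an ample bundle, Deng, Hu and Qin showed that the strictness can be supplied by the boundary instead. They add a steep weight near the boundary, and a thin layer there contributes a definite amount of positivity, governed by the Levi form.

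A similar effect occurs here for another fiber integral. After blowing up $Z$ we have a hypersurface $E$, and a thin tube around $E$ is a smooth family of discs over $E$. For suitable metrics the Levi form of the boundary of the tube has negative trace. Combining this sign with a steep weight gives the following estimate.

\begin{thm}\label{thm:layer}
Let $Y$ be a complex manifold of dimension $m\geq 2$, and let $E\subset Y$ be a compact smooth hypersurface such that $\OO(-E)|_E$ is not pseudoeffective. Then there are a Hermitian metric $\gamma$ on $Y$ with $dd^c\gamma^{m-2}|_E=0$, a neighborhood $W$ of $E$, and a constant $\delta>0$ with the following property. Let $\mu:M\to Y$ be a proper modification, with $M$ smooth and $\mu^{-1}(E)$ a simple normal crossing divisor (for instance the identity). Then every smooth closed semipositive $(1,1)$-form $\eta$ on $M$ satisfies
\begin{equation}\label{eq:layer}
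\delta\int_{\mu^{-1}(W)}\eta\wedge\mu^*\gamma^{m-1}\leq\int_{\mu^*E}\eta\wedge\mu^*\gamma^{m-2}.
\end{equation}
\end{thm}

The right side of \eqref{eq:layer} is cohomological, while the left side controls $\eta$ in all directions on an open set. The tube need not be biholomorphic to a tube in the normal bundle. We carry out the layer computation directly, and do not quote the curvature theorems of \cite{DHQ}.

The rest of the argument has two steps. First, Demailly's mass concentration \cite{Dem93} turns \eqref{eq:layer} into a bound for the volume of a K\"ahler class in terms of its restriction to $E$, and this gives Theorem \ref{thm:nef}. To make use of Zariski density we pass to currents with analytic singularities, as Ou \cite{Ou} does in his K\"ahler version of Bost's algebraicity criterion. The volume bound is a transcendental counterpart of the section counting behind \cite{Ott16}. Second, we find a rational K\"ahler class by maximizing a function on the nef cone. The function is a variant of the one studied by Lehmann and Xiao \cite{LX16}, with one logarithmic barrier for each subvariety. The Demailly--P\u aun theorem \cite{DP04} keeps the maximum away from the boundary of the cone, and the Hodge--Riemann relations force it to lie in a rational subspace of $H^{1,1}$.

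The paper is organized as follows. Known results are gathered in \S\ref{sec:prelim}. Theorems \ref{thm:layer}, \ref{thm:nef} and \ref{thm:general} are proved in \S\ref{sec:layer}, \S\ref{sec:nef} and \S\ref{sec:general} respectively, and the corollaries in \S\ref{sec:cor}. In \S\ref{sec:ample} we return to ample normal bundles and obtain Theorems \ref{thm:ample} and \ref{thm:curve}.

\section{Preliminaries}\label{sec:prelim}

We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalize Lelong numbers so that $\log|z|^2$ has Lelong number $1$ at the origin. The restriction of a form to a submanifold means its pull-back.

\subsection{K\"ahler classes and nef classes}

Let $X$ be a compact K\"ahler manifold of dimension $n$ and let $\omega$ be a K\"ahler class. A nef class contains a closed positive current, so
\begin{equation}\label{eq:nefdegree}
\int_X\alpha\,\omega^{n-1}>0\quad\text{for every nonzero nef class }\alpha.
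\end{equation}

\begin{lem}[{\cite[Main Theorem 0.1]{DP04}}]\label{lem:DP}
The cone $\K(X)$ is a connected component of the set of classes $\alpha\in H^{1,1}(X,\R)$ such that $\int_V\alpha^{\dim V}>0$ for all irreducible analytic sets $V\subset X$ of positive dimension. In particular, a nef class in this set is K\"ahler.
\end{lem}

\begin{lem}\label{lem:HR}
Let $V\subset X$ be an irreducible analytic set of dimension $p\geq2$. Let $\sigma\in H^{2,0}(X)$, and let $v\in H^{1,1}(X,\R)$ satisfy $\int_V\omega^{p-1}v=0$. Then
$$\int_V\omega^{p-2}\sigma\bar\sigma\geq0,\qquad \int_V\omega^{p-2}v^2\leq0.$$
When $V=X$, equality holds only for $\sigma=0$ and for $v=0$ respectively.
\end{lem}

\begin{proof}
For $V=X$ these are the Hodge--Riemann relations. For general $V$, the first inequality holds pointwise on the regular part. For the second, take a K\"ahler resolution $\tilde V\to V$. The Hodge index theorem gives
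$$\Big(\int_{\tilde V}w^{p-1}v\Big)^2\geq\int_{\tilde V}w^p\cdot\int_{\tilde V}w^{p-2}v^2$$
for all K\"ahler classes $w$ on $\tilde V$. Let $w$ tend to the pull-back of $\omega$, and use $\int_V\omega^p>0$.
\end{proof}

\subsection{Gauduchon metrics and pseudoeffectivity}

A Hermitian metric $\gamma$ on a manifold of dimension $k$ is a Gauduchon metric if $dd^c\gamma^{k-1}=0$. The next lemma is known; see also \cite{Yan19}.

\begin{lem}\label{lem:gauduchon}
Let $L$ be a holomorphic line bundle on a compact complex manifold $E$ of dimension $k\geq1$. If $L^{-1}$ is not pseudoeffective, then there are a Gauduchon metric $\gamma$ on $E$ and a smooth Hermitian metric on $L$ whose Chern form $\theta$ satisfies $\theta\wedge\gamma^{k-1}>0$ everywhere.
\end{lem}

\begin{proof}
Let $\theta_0$ be any Chern form of $L$. By Lamari's lemma \cite[Lemme 3.3]{Lam99}, $L^{-1}$ is pseudoeffective if and only if $\int_E\theta_0\wedge\gamma^{k-1}\leq0$ for all Gauduchon metrics $\gamma$. So for one such metric we have $\int_E\theta_0\wedge\gamma^{k-1}=c\int_E\gamma^k$ with $c>0$. The image of $v\mapsto dd^cv\wedge\gamma^{k-1}$ consists of the smooth forms of top degree with integral zero \cite{Gau84}. We can therefore solve $(\theta_0+dd^cv)\wedge\gamma^{k-1}=c\gamma^k$.
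\end{proof}

\subsection{Mass concentration}

The following lemma is due to Demailly \cite{Dem92,Dem93}. We recall the proof, since \cite{Dem93} is written for line bundles.

\begin{lem}\label{lem:mass}
Let $\eta$ be a K\"ahler form on a compact manifold $X$ of dimension $n$, and let $x\in X$. There is an $\eta$-plurisubharmonic function $u$ such that:
\begin{itemize}
\item[(i)] $\{u=-\infty\}$ is a proper analytic subset of $X$;
\item[(ii)] the Lelong number satisfies $\nu(u,x)\geq\frac14\big(\int_X\eta^n\big)^{1/n}$;
\item[(iii)] $u$ is the decreasing limit of smooth functions $u_j$ with $\eta+dd^cu_j>0$.
\end{itemize}
\end{lem}

\begin{proof}
Put $t=\frac23(\int_X\eta^n)^{1/n}$. Choose coordinates $z$ centered at $x$ such that $\eta=dd^cp$ near the closure of the unit ball $B$. For $r>0$ let $\chi_r=\log(|z|^2+r^2)$. The measure $(dd^c\chi_r)^n$ has total mass $1$ on $\C^n$. Hence there is a smooth positive volume form on $X$, of total mass $\int_X\eta^n$, that dominates $(t\,dd^c\chi_r)^n$ on $B$. By Yau's theorem \cite{Yau78} it equals $(\eta+dd^cw_r)^n$, where $\eta+dd^cw_r>0$ and $\sup w_r=0$.

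Since $\chi_r\geq0$ on $\partial B$, the comparison principle gives $p+w_r\leq t\chi_r+\sup_Bp$ on $B$. An $L^1$ limit $w$ of the $w_r$ as $r\to0$ thus has $\nu(w,x)\geq t$. Now $\eta+dd^c(w/2)\geq\eta/2$. By \cite{Dem92}, we can approximate $w/2$ by $\eta$-plurisubharmonic functions with analytic singularities whose Lelong numbers converge to those of $w/2$. This gives (i) and (ii). Property (iii) holds for every $\eta$-plurisubharmonic function \cite{Dem92,BK07}.
\end{proof}

\section{The proof of Theorem \ref{thm:layer}}\label{sec:layer}

Let $Y$ and $E$ be as in Theorem \ref{thm:layer}, and let $s$ be the canonical section of $\OO(E)$. Apply Lemma \ref{lem:gauduchon} to $\OO(E)|_E$ and extend the two metrics smoothly to $Y$. We get a metric on $\OO(E)$ with Chern form $\theta$, and a Hermitian metric $\gamma$ on $Y$, such that $\Gamma:=\gamma^{m-2}$ satisfies
\begin{equation}\label{eq:choice}
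dd^c\Gamma|_E=0,\qquad(\theta\wedge\Gamma)|_E>0.
\end{equation}
The Lelong--Poincar\'e formula reads $dd^c\log|s|^2=[E]-\theta$.

In a local frame, write $|s|^2=|\zeta|^2e^{-\phi}$ with $\zeta$ holomorphic, and put $\kappa=\partial\zeta-\zeta\,\partial\phi$. Then
$$b:=\frac{i}{2\pi}e^{-\phi}\kappa\wedge\bar\kappa$$
is a globally defined smooth semipositive form. Outside $E$ it equals $\frac{i}{2\pi}|s|^2\,\partial\log|s|^2\wedge\bar\partial\log|s|^2$. Fix a neighborhood $Y_0\Subset Y$ of $E$ on whose closure $b$ does not vanish. There $H:=\ker\kappa$ is a smooth field of complex hyperplanes. It coincides with $T_E$ along $E$, and elsewhere with the complex tangent space of the level set of $|s|$. The Levi form of that level set, for the defining function $\log|s|^2$, is $-\theta|_H$.

For small $\epsilon>0$, the tube $\Omega_\epsilon=\{y\in Y_0:|s(y)|<\epsilon\}$ is relatively compact in $Y_0$. On $\Omega_\epsilon$ we set
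$$t=\frac{|s|}{\epsilon},\qquad \psi=2(t-1-\log t)=2\int_t^1\frac{1-\tau}{\tau}\,d\tau,$$
and we extend the weight $\psi$ by zero to $Y$. It is of class $C^{1,1}$ outside $E$. As a function of $\log|s|^2$, it has first derivative $t-1$ and second derivative $t/2$ in the tube. So on $\Omega_\epsilon\setminus E$ we have
$$dd^c\psi=\Theta:=(1-t)\,\theta+\frac{b}{2\epsilon^2t}.$$
Define
$$S=\Theta\wedge\Gamma-\psi\,dd^c\Gamma$$
on $\Omega_\epsilon\setminus E$, and extend $\Theta$ and $S$ by zero. The first lemma moves an integral over $E$ into the tube.

\begin{lem}\label{lem:identity}
Let $\mu:M\to Y$ be as in Theorem \ref{thm:layer}. For every smooth closed $(1,1)$-form $\eta$ on $M$,
$$\int_{\mu^*E}\eta\wedge\mu^*\Gamma=\int_M\eta\wedge\mu^*S.$$
\end{lem}

\begin{proof}
On the tube, $\psi=2t-\log|s|^2+\text{const}$. Near a point of $\mu^{-1}(E)$ we can write $t\circ\mu=|z_1|^{a_1}\cdots|z_k|^{a_k}e^v$, with positive integers $a_i$ and $v$ smooth. This function has locally integrable second derivatives in the sense of distributions. Hence $\mu^*\Theta$ is integrable, and
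$$dd^c(\psi\circ\mu)=\mu^*\Theta-[\mu^*E]$$
as currents. The function $\psi\circ\mu$ has compact support because $\mu$ is proper. Test the last identity against $\eta\wedge\mu^*\Gamma$. As $\eta$ is closed, $dd^c(\eta\wedge\mu^*\Gamma)=\eta\wedge\mu^*dd^c\Gamma$, and the lemma follows.
\end{proof}

The second lemma is the layer computation. The steep term $b/(2\epsilon^2t)$ controls the directions in $H$ and absorbs the mixed terms. The remaining direction is controlled by the Levi form.

\begin{lem}\label{lem:pointwise}
There is $\delta>0$ such that the following holds for all small $\epsilon$. At every point of $\Omega_\epsilon\setminus E$, every semipositive $(1,1)$-form $\eta$ satisfies
$$\eta\wedge S\geq2\delta(1-t)\,\eta\wedge\gamma^{m-1}.$$
\end{lem}

\begin{proof}
The constants below are independent of $\epsilon$, of the point, and of $\eta$. Take a $\gamma$-orthonormal basis $e_1,\dots,e_m$ of the tangent space with $e_1,\dots,e_{m-1}\in H$. Let $(\eta_{j\bar k})$ be the matrix of $\eta$, and put
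$$A=\sum_{j<m}\eta_{j\bar j},\qquad B=\eta_{m\bar m}.$$
By semipositivity, $|\eta_{j\bar k}|\leq A$ and $|\eta_{j\bar m}|\leq\sqrt{AB}$ for $j,k<m$. So for a smooth real $(m-1,m-1)$-form $\Phi$ on $Y$ we have on $Y_0$
$$\Big|\frac{\eta\wedge\Phi}{\gamma^m}-q(\Phi)B\Big|\leq C_\Phi\,(A+\sqrt{AB}),$$
where $q(\Phi)$ is the smooth function defined by $\Phi|_H=m\,q(\Phi)\,\gamma^{m-1}|_H$. Since $H=T_E$ along $E$, \eqref{eq:choice} provides $\delta>0$ and $C>0$ such that
$$q(\theta\wedge\Gamma)\geq4\delta,\qquad|q(dd^c\Gamma)|\leq C|s|$$
near $E$. Moreover $b$ has rank one and kernel $H$, so $\eta\wedge b\wedge\Gamma\geq2cA\,\gamma^m$ for some $c>0$.

Put $\lambda=1-t$ and $\Lambda=1+2\log(1/t)$. The integral formula for $\psi$ gives $0\leq\psi\leq2\lambda\log(1/t)$, so $\lambda+\psi\leq\lambda\Lambda$. Also $t\Lambda\leq t\Lambda^2\leq4$ for $0<t\leq1$. After enlarging $C$, we get
$$\frac{\eta\wedge S}{\gamma^m}\geq\frac{c}{\epsilon^2t}A+\lambda\,(4\delta-C\epsilon t\Lambda)B-C\lambda\Lambda\,(A+\sqrt{AB}).$$
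For small $\epsilon$ we have $C\epsilon t\Lambda\leq\delta$, and always $C\Lambda\sqrt{AB}\leq\delta B+\frac{C^2}{4\delta}\Lambda^2A$. With $C'=C+\frac{C^2}{4\delta}$, it follows that
$$\frac{\eta\wedge S}{\gamma^m}\geq\frac1t\Big(\frac{c}{\epsilon^2}-4C'\Big)A+2\delta\lambda B.$$
For small $\epsilon$ the right side is at least $2\delta\lambda(A+B)$. This proves the lemma, because $A+B=m\,\eta\wedge\gamma^{m-1}/\gamma^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layer}]
Fix $\epsilon$ and $\delta$ as in Lemma \ref{lem:pointwise}, and let $W=\Omega_{\epsilon/2}$. The map $\mu$ is a local isomorphism almost everywhere. Hence $\eta\wedge\mu^*S\geq0$ almost everywhere on $M$, and $\eta\wedge\mu^*S\geq\delta\,\eta\wedge\mu^*\gamma^{m-1}$ almost everywhere on $\mu^{-1}(W)$. Lemma \ref{lem:identity} now gives \eqref{eq:layer}.
\end{proof}

\section{The proof of Theorem \ref{thm:nef}}\label{sec:nef}

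We work in a setting that will also serve for Theorem \ref{thm:general}. Let $Y$ be a complex manifold of dimension $m$, and let $Z\subset Y$ be a compact K\"ahler submanifold whose conormal bundle is not pseudoeffective. Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$, and let $f:Y\dashrightarrow X$ be a meromorphic map with Zariski dense image. By the identity principle, the image of every nonempty open subset of $Y$ is still Zariski dense.

Let $\hat Y\to Y$ be the blow-up of $Z$, with exceptional divisor $E=P(N)$. Then $\OO(-E)|_E=\OO(1)$ is not pseudoeffective. Replace $\hat Y$ by a relatively compact connected neighborhood of $E$. By Hironaka's theorems \cite{Hir75,BM97}, there is a finite composition $\mu:M\to\hat Y$ of blow-ups with smooth centers such that $f$ induces a holomorphic map $g:M\to X$ and
$$\mu^*E=\sum_ia_iE_i$$
has simple normal crossing support. The maps $E_i\to E\to Z$ are projective. So the compact manifolds $E_i$ are K\"ahler, and they are projective if $Z$ is.

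Let $\gamma$, $W$ and $\delta$ be given by Theorem \ref{thm:layer} for $E\subset\hat Y$. For a class $\alpha\in H^{1,1}(X,\R)$ with a smooth representative $\eta$ of type $(1,1)$, put
$$D(\alpha)=\sum_ia_i\int_{E_i}g^*\eta\wedge\mu^*\gamma^{m-2}.$$
The form $\mu^*\gamma^{m-2}$ is $dd^c$-closed on each $E_i$, because $\mu(E_i)\subset E$. By the $\partial\bar\partial$-lemma on $E_i$, the number $D(\alpha)$ depends only on the classes $g^*\alpha|_{E_i}$. Thus $D$ is a linear form on $H^{1,1}(X,\R)$, and $D(\alpha)=0$ if all these classes vanish.

\begin{lem}\label{lem:volume}
There is a constant $C>0$ such that every K\"ahler class $\alpha$ on $X$ satisfies
$$\Big(\int_X\alpha^n\Big)^{1/n}\leq C\,D(\alpha).$$
\end{lem}

\begin{proof}
Fix a coordinate ball $B\Subset\mu^{-1}(W)$, with center $y$, such that $\mu$ is a local isomorphism near $\overline B$. Let $\eta\in\alpha$ be a K\"ahler form, and take $u$ and $u_j$ from Lemma \ref{lem:mass} for the point $x=g(y)$. The forms $g^*(\eta+dd^cu_j)$ are smooth, closed and semipositive, so Theorem \ref{thm:layer} gives
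$$\int_Bg^*(\eta+dd^cu_j)\wedge\mu^*\gamma^{m-1}\leq\delta^{-1}D(\alpha).$$
The set $\{u=-\infty\}$ is a proper analytic subset and $g(M)$ is Zariski dense, so $u\circ g\not\equiv-\infty$. Hence $u_j\circ g\to u\circ g$ in $L^1_{\rm loc}$, and the closed positive current $T=g^*\eta+dd^c(u\circ g)$ satisfies
$$\int_BT\wedge\mu^*\gamma^{m-1}\leq\delta^{-1}D(\alpha).$$
By Lelong's monotonicity formula, $\nu(T,y)$ is at most a fixed multiple of this mass. On the other hand, Lelong numbers do not decrease under holomorphic pull-back, so
$$\nu(T,y)\geq\nu(u,x)\geq\frac14\Big(\int_X\alpha^n\Big)^{1/n}.\qedhere$$
\end{proof}

\begin{lem}\label{lem:vanish}
If $\alpha$ is a nef class on $X$ with $g^*\alpha|_{E_i}=0$ for all $i$, then $\alpha=0$.
\end{lem}

\begin{proof}
Let $\omega$ be a K\"ahler class and $\tau>0$. We have $D(\alpha)=0$, and intersection numbers of nef classes are nonnegative. Lemma \ref{lem:volume} therefore gives
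$$n\,\tau^{n-1}\int_X\alpha\,\omega^{n-1}\leq\int_X(\alpha+\tau\omega)^n\leq C^n\tau^nD(\omega)^n.$$
Divide by $\tau^{n-1}$ and let $\tau\to0$. By \eqref{eq:nefdegree} we get $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
Take $Y=X$ and $f=\mathrm{id}$. Then $g(E_i)\subset Z$ for all $i$. A nef class that restricts to zero on $Z$ thus satisfies the hypothesis of Lemma \ref{lem:vanish}.
\end{proof}

\section{The proof of Theorem \ref{thm:general}}\label{sec:general}

It remains to pass from information about nef classes to a rational K\"ahler class. This is done in the next lemma; for earlier results in this direction see \cite{OP04,Lin}.

\begin{lem}\label{lem:proj}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$. Let $h_i:F_i\to X$ be finitely many holomorphic maps from projective manifolds of positive dimension. Suppose that the only nef class $\alpha$ with $h_i^*\alpha=0$ for all $i$ is $\alpha=0$. Then $X$ is projective.
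\end{lem}

\begin{proof}
Write $\mathcal H=H^2(X,\R)=\mathcal H^{1,1}\oplus\mathcal H'$, where $\mathcal H'$ is the space of real classes in $H^{2,0}\oplus H^{0,2}$, and fix a norm on $\mathcal H$. Choose an ample integral class $A_i$ on each $F_i$, and put
$$\ell(a)=\sum_i\int_{F_i}h_i^*a\cdot A_i^{\dim F_i-1},\qquad a\in\mathcal H.$$
This linear form is rational on $H^2(X,\Q)$ and vanishes on $\mathcal H'$. By \eqref{eq:nefdegree} on the $F_i$, it is positive on nonzero nef classes. So there is $c>0$ with $\ell(a)\geq c\|a\|$ on the nef cone.

\medskip
\emph{Step 1: a distinguished K\"ahler class.}
The irreducible analytic subsets of $X$ represent countably many homology classes. Choose a sequence $V_1=X,V_2,\dots$ of such subsets, of dimensions $p_j\geq1$, representing all those classes of positive dimension; repetitions are allowed. Put
$$P_j(a)=\int_{V_j}a^{p_j},\qquad a\in\mathcal H.$$
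These are polynomials with rational coefficients. Fix a K\"ahler class $\omega_0$ and let $Q_j=P_j/P_j(\omega_0)$. Representing a basis of $\mathcal H$ by smooth forms, we see that the $Q_j$ form a bounded family of polynomials of degree at most $n$.

If $a$ is K\"ahler, then $a-r\omega_0$ is K\"ahler for some $0<r<1$, so $Q_j(a)\geq r^n$ for all $j$. By equicontinuity, the $Q_j$ have a common positive lower bound on a neighborhood of $a$ in $\mathcal H$. Hence
$$\Psi(a)=\sum_j2^{-j}\log Q_j(a)$$
is smooth near $\K(X)$ in $\mathcal H$ and can be differentiated term by term.

On the nef cone all $Q_j$ are nonnegative. There $\Psi$ is an upper semicontinuous function with values in $[-\infty,\infty)$, and $\Psi(a)\leq C+n\log(1+\|a\|)$. Therefore $\Psi-\ell$ attains its maximum over the nef cone at some class $\omega$. The maximum is finite, so $P_j(\omega)>0$ for all $j$. By Lemma \ref{lem:DP}, $\omega$ is K\"ahler.

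It follows that the differential of $\Psi-\ell$ at $\omega$ vanishes on $\mathcal H^{1,1}$. It also vanishes on $\mathcal H'$, for reasons of type. With $c_j=2^{-j}p_j/P_j(\omega)>0$, this means
\begin{equation}\label{eq:critical}
\ell(b)=\sum_jc_j\int_{V_j}\omega^{p_j-1}b\qquad\text{for all }b\in\mathcal H.
\end{equation}

\medskip
\emph{Step 2: infinitesimal symmetries fix $\omega$.}
Let $\g$ be the space of endomorphisms $\xi$ of $\mathcal H$ such that $\ell\circ\xi=0$ and
\begin{equation}\label{eq:invariance}
\int_{V_j}a^{p_j-1}\,\xi(a)=0\qquad\text{for all }a\in\mathcal H\text{ and all }j.
\end{equation}
Let $\xi\in\g$ and $v=\xi(\omega)$. We claim that $v=0$. Differentiating \eqref{eq:invariance} at $a=\omega$ in a direction $b$ gives
$$(p_j-1)\int_{V_j}\omega^{p_j-2}\,b\,v+\int_{V_j}\omega^{p_j-1}\,\xi(b)=0,$$
where the first term is absent if $p_j=1$. Multiply by $c_j$ and sum over $j$. By \eqref{eq:critical}, the second terms add up to $\ell(\xi(b))=0$. Thus
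\begin{equation}\label{eq:kernel}
\sum_{p_j\geq2}c_j(p_j-1)\int_{V_j}\omega^{p_j-2}\,b\,v=0\qquad\text{for all }b\in\mathcal H.
\end{equation}

Write $v=v_0+\sigma+\bar\sigma$ with $v_0\in\mathcal H^{1,1}$ and $\sigma\in H^{2,0}$. Taking $a=\omega$ in \eqref{eq:invariance} shows that $\int_{V_j}\omega^{p_j-1}v_0=0$ for all $j$. For $b=\sigma+\bar\sigma-v_0$, the $j$-th integral in \eqref{eq:kernel} equals
$$2\int_{V_j}\omega^{p_j-2}\sigma\bar\sigma-\int_{V_j}\omega^{p_j-2}v_0^2.$$
This is nonnegative by Lemma \ref{lem:HR}. So all these integrals vanish. The one for $V_1=X$ gives $\sigma=0$ and $v_0=0$, as claimed.

\medskip
\emph{Step 3: rationality.}
The space $\g$ is defined by linear equations with rational coefficients, so it has a basis of rational endomorphisms. Hence the subspace
$$\mathcal H_0=\{a\in\mathcal H:\xi(a)=0\text{ for all }\xi\in\g\}$$
is spanned by rational classes. It contains $\omega$ by Step 2.

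Let $J$ be the real endomorphism of $\mathcal H$ that acts by $i$, $0$, $-i$ on $H^{2,0}$, $H^{1,1}$, $H^{0,2}$. Integration over $V_j$ only sees the component of type $(p_j,p_j)$, so $P_j\circ e^{\tau J}=P_j$ for all real $\tau$. Also $\ell\circ J=0$. Thus $J\in\g$, and $\mathcal H_0\subset\ker J=\mathcal H^{1,1}$. The rational points of $\mathcal H_0$ close to $\omega$ are therefore K\"ahler classes, and $X$ is projective by Kodaira's embedding theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume $\dim X\geq2$, and we use the notation of \S\ref{sec:nef}. Since $Z$ is projective, the $E_i$ are projective manifolds of dimension $m-1\geq1$. By Lemma \ref{lem:vanish}, the maps $g|_{E_i}:E_i\to X$ satisfy the hypothesis of Lemma \ref{lem:proj}.
\end{proof}

\section{Some consequences of Theorem \ref{thm:general}}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
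If $Z$ is projective, apply Theorem \ref{thm:general} to the identity map of $X$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moishezon}]
(1) Let $f$ be such a map, and let $V$ be the smallest closed analytic set containing its image. It is irreducible because $Y$ is connected. Take a K\"ahler resolution $\tilde V\to V$. The image of $f$ is not contained in the analytic set over which this resolution fails to be an isomorphism. So $f$ lifts to a meromorphic map $Y\dashrightarrow\tilde V$ with Zariski dense image. By Theorem \ref{thm:general}, $\tilde V$ is projective, and hence $V$ is Moishezon. If $f$ is not constant, then $\dim\tilde V\geq1$, and a nonconstant rational function on $\tilde V$ pulls back to a nonconstant meromorphic function on $Y$.

(2) Apply Theorem \ref{thm:general} to a bimeromorphic map from $Y$ to a compact K\"ahler manifold.
\end{proof}

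\section{Deduction of Theorems \ref{thm:ample} and \ref{thm:curve}}\label{sec:ample}

\subsection{Ampleness along curves}

If the conormal bundle is pseudoeffective, the sublevel sets of the function $u$ in Definition \ref{def} form pseudoconvex families of circular domains in $N$. The maximum principle shows that positivity of $N$ along enough curves rules this out.

\begin{lem}\label{lem:curves}
Let $Z$ be a compact submanifold of a complex manifold, with normal bundle $N$. Let $\Sigma\subset Z$ be the union of the images of all holomorphic maps $\iota:C\to Z$ such that $C$ is a smooth compact curve and $\iota^*N$ is ample. If $\Sigma$ is not a set of measure zero, then the conormal bundle of $Z$ is not pseudoeffective.
\end{lem}

\begin{proof}
Suppose that $u$ is as in Definition \ref{def}(1). Since $u$ is locally integrable, the points of $Z$ over which $u\equiv-\infty$ form a set of measure zero. So for one of the maps $\iota:C\to Z$, the pull-back of $u$ to $\iota^*N$, again denoted by $u$, is not identically $-\infty$.

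An ample bundle on a curve has a Hermitian metric $h$ with Griffiths positive curvature \cite{Ume73}. The function $u(v)-\log|v|_h^2$ descends to an upper semicontinuous function on the compact manifold $P(\iota^*N)$. It therefore attains a finite maximum at some nonzero vector $v_0$, lying over a point $z_0\in C$. Extend $v_0$ to a local holomorphic section $v(z)$ whose covariant derivative vanishes at $z_0$. Griffiths positivity gives $dd^c\log|v(z)|_h^2<0$ near $z_0$. Hence $u(v(z))-\log|v(z)|_h^2$ is strictly subharmonic near $z_0$, although it has a local maximum there. This is a contradiction.
\end{proof}

\subsection{The proof of the two conjectures}

Assume that $Z$ has ample normal bundle $N$. Then $\det N$ is ample, so $Z$ is projective. Every point of $Z$ lies on a smooth curve in $Z$, and $N$ is ample on that curve. By Lemma \ref{lem:curves}, the conormal bundle of $Z$ is not pseudoeffective.

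\begin{proof}[Proof of Theorem \ref{thm:ample}]
By the preceding paragraph, $Z$ satisfies the assumptions of Corollary \ref{cor:iff} and is projective. Hence $X$ is projective. In particular $a(X)=\dim X\geq\dim Z+1$, which is Conjecture \ref{conj}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Let $\alpha$ be a nonzero nef class on $X$. By Theorem \ref{thm:nef}, its restriction to $C$ is a nonzero nef class, so $\int_C\alpha>0$. Hence $[C]$ is an interior point of $\K^*(X)$, which is Conjecture \ref{conj}(2).
\end{proof}

The same proof shows that $X$ is projective whenever $Z$ is projective and $N$ is ample on the general member of a covering family of curves in $Z$.

\begin{thebibliography}{Cam91}

\bibitem[Ber09]{Ber09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem[BM97]{BM97} E. Bierstone and P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. \textbf{128} (1997), 207--302.

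\bibitem[BK07]{BK07} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007), 2089--2093.

\bibitem[Cam91]{Cam91} F. Campana, \emph{On twistor spaces of the class $\mathcal C$}, J. Differential Geom. \textbf{33} (1991), 541--549.

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[Dem93]{Dem93} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993), 323--374.

\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. (2) \textbf{159} (2004), 1247--1274.

\bibitem[DHQ]{DHQ} F. Deng, J. Hu and X. Qin, \emph{Curvature strict positivity of direct image bundles associated to pseudoconvex families of domains}, arXiv preprint, January 2023.

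\bibitem[Gau84]{Gau84} P. Gauduchon, \emph{La $1$-forme de torsion d'une vari\'et\'e hermitienne compacte}, Math. Ann. \textbf{267} (1984), 495--518.

\bibitem[Hir75]{Hir75} H. Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. \textbf{97} (1975), 503--547.

\bibitem[Lam99]{Lam99} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999), 263--285.

\bibitem[LX16]{LX16} B. Lehmann and J. Xiao, \emph{Convexity and Zariski decomposition structure}, Geom. Funct. Anal. \textbf{26} (2016), 1135--1189.

\bibitem[Lin]{Lin} H.-Y. Lin, \emph{On the dual positive cones and the algebraicity of a compact K\"ahler manifold}, arXiv:2001.10654.

\bibitem[Moi66]{Moi66} B. Moishezon, \emph{On $n$-dimensional compact complex varieties with $n$ algebraically independent meromorphic functions I--III}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{30} (1966).

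\bibitem[OP04]{OP04} K. Oguiso and Th. Peternell, \emph{The dual K\"ahler cone of compact K\"ahler threefolds}, Comm. Anal. Geom. \textbf{12} (2004), 1131--1154. Numbering as in arXiv:math/0107224.

\bibitem[Ott16]{Ott16} J. C. Ottem, \emph{On subvarieties with ample normal bundle}, J. Eur. Math. Soc. \textbf{18} (2016), 2459--2468.

\bibitem[Ou]{Ou} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem[Pet12]{Pet12} Th. Peternell, \emph{Compact subvarieties with ample normal bundles, algebraicity, and cones of cycles}, Michigan Math. J. \textbf{61} (2012), 875--889.

\bibitem[Ume73]{Ume73} H. Umemura, \emph{Some results in the theory of vector bundles}, Nagoya Math. J. \textbf{52} (1973), 97--128.

\bibitem[Yan19]{Yan19} X. Yang, \emph{A partial converse to the Andreotti--Grauert theorem}, Compos. Math. \textbf{155} (2019), 89--99.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

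\end{thebibliography}

\end{document}
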